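\documentclass[10pt]{amsart}
\usepackage[hmargin=32mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\NT}{N_G(T)}
\newcommand{\Ut}{\widetilde{\mathcal U}}
\newcommand{\uw}{{\underline w}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\Av}{\operatorname{Av}}
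\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Motivic Character Sheaves and the Motives of Lusztig Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Concini, Lusztig and Procesi showed that the homology of a Springer fiber is computed by its algebraic cycles. Springer fibers are the case $w=1$ of the Lusztig varieties $Y_w(g)$, from whose cohomology character sheaves are built. We prove that $Y_w(g)$ has a mixed Tate rational motive for every complex connected reductive group, every element $g$ and every $w$. The same holds for the intersection of any conjugacy class with any Bruhat cell. In particular the rational Chow groups of these varieties are identified with the lowest weight part of their homology. The proof characterizes, in terms of the Jordan decomposition, the motives obtained from the Hecke category by the horocycle correspondence.

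As an application, we show that representation varieties in reductive groups are mixed Tate for the fundamental groups of all branched surfaces. These include the generalized Baumslag--Solitar groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that the varieties underlying the theory of character sheaves have mixed Tate motives, and draws consequences for representation varieties. We first recall the case of Springer fibers, and then state our results in Sections \ref{s:lusztig}--\ref{s:applications}.

All varieties are complex, and all motives and Chow groups have rational coefficients. We call a variety \emph{Tate} if its motive with compact support is mixed Tate.

\subsection{Springer fibers and Lusztig varieties}\label{s:lusztig}

Let $G$ be a connected reductive group with Borel subgroup $B=TU$, Weyl group $W$ and flag variety $\cB$. The Springer fiber of $g\in G$ is its fixed locus $\cB_g\subset\cB$.

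\begin{thm}[\cite{DLP}]\label{t:DLP}
The odd homology of $\cB_g$ vanishes, and the cycle map $\CH_i(\cB_g)\to H_{2i}(\cB_g)$ is an isomorphism for all $i$, even with integral coefficients.
\end{thm}

Eberhardt \cite{Eb} lifted this to the statement that $\cB_g$ has a pure Tate motive.

Springer fibers belong to a larger family. Let $\cO_w\subset\cB\times\cB$ be the $G$-orbit indexed by $w\in W$.

\begin{defn}
Let $g\in G$ and $\uw=(w_1,\dots,w_r)\in W^r$, with $r\geq1$. The \emph{Lusztig variety} is
$$Y_\uw(g)=\{(B_0,\dots,B_r)\in\cB^{r+1} : (B_{i-1},B_i)\in\cO_{w_i},\ B_r=gB_0g^{-1}\}.$$
Replacing each $\cO_{w_i}$ by its closure defines a projective variety $\overline Y_\uw(g)$.
\end{defn}

These are the fibers of the maps to $G$ used in \cite{L2} to define unipotent character sheaves. Their geometry is well understood in special cases. For $w=1$ we have Theorem \ref{t:DLP}. For $g$ regular semisimple they are smooth and carry a torus action with finitely many fixed points; see \cite{AN,BHL} for their cohomology. For $w$ elliptic of minimal length and $g$ in the associated unipotent class, the centralizer of $g$ acts with finitely many orbits \cite{L3}.

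For general $(g,w)$ one asks whether $Y_w(g)$ is still Tate. To our knowledge this has been open. Lusztig's classification of character sheaves gives strong information about the cohomology of $Y_w(g)$, but it does not by itself produce algebraic cycles or bound Chow groups. Our first result answers the question.

\begin{thm}[Section \ref{s:proofs}]\label{t:A}
For every $g\in G$ and every $\uw$, the varieties $Y_\uw(g)$ and $\overline Y_\uw(g)$ are Tate. For every conjugacy class $C\subset G$ and every $w\in W$, the variety $C\cap BwB$ is Tate.
\end{thm}

\begin{cor}[Appendix \ref{a:cycles}]\label{c:cycles}
Let $X$ be any of the varieties in Theorem \ref{t:A}. The mixed Hodge structure on $H_c^\bullet(X,\Q)$ is of Hodge--Tate type, and for all $i$ the cycle map is an isomorphism
$$\CH_i(X)\xrightarrow{\ \sim\ }W_{-2i}H^{BM}_{2i}(X,\Q).$$
\end{cor}

Thus rational and homological equivalence agree on $X$, and every homology class of lowest weight is algebraic.

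\subsection{Motivic character sheaves}\label{s:motivic}

Theorem \ref{t:A} follows from a statement about motives over $G$. For a morphism $f:X\to Y$ we write $[X]_Y=f_!\Q\in\DM(Y)$. We write $\langle-\rangle$ for the subcategory generated under shifts, Tate twists, cones and direct sums. Consider the two endofunctors of $\DM(G)$
$$\Av(K)=m_!(\Q_U\boxtimes K\boxtimes\Q_U),\qquad \Ch(K)=c_!(\Q_G\boxtimes K),$$
where $m(u,g,u')=ugu'$ and $c(x,g)=xgx^{-1}$.

\begin{defn}\label{d:main}\
\begin{enumerate}
\item For a torus $A$, the category of \emph{toric motives} is $\cT(A)=\langle[S]_A\rangle$, where $S\to A$ runs over all morphisms of varieties from tori.
\item The \emph{toric Hecke category} is $\cH(G)=\langle\Av[S]_G\rangle$, where $S\to\NT\subset G$ runs over all morphisms from tori. The category of \emph{motivic character sheaves} is $\cC(G)=\langle\Ch(\cH(G))\rangle$.
\item A \emph{$G$-space} is a $G$-variety $X$ with a morphism $f:X\to G$ which is equivariant for conjugation. It is \emph{admissible} if $[X]_G\in\cC(G)$.
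\item A \emph{commuting family} is a morphism $\gamma:S\to G$ of the form $\gamma(z)=\phi(z)g$, where $S$ is a torus, $g\in G$, and $\phi:S\to Z_G(g)$ is a homomorphism.
\end{enumerate}
\end{defn}

\begin{thm}[Theorem \ref{t:horocycle}, Section \ref{s:proofs}]\label{t:B}
For a $G$-space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is admissible.
\item $\Av[X]_G$ lies in $\cH(G)$.
\item $\gamma^*[X]_G$ lies in $\cT(S)$ for every commuting family $\gamma:S\to G$.
\end{enumerate}
If they hold, then $X$ and all fibers of $X\to G$ are Tate.
\end{thm}

Condition (2) refers to the Bruhat decomposition, and is preserved by convolution. Condition (3) refers to the Jordan decomposition, and is preserved by fiber products and by pullback along power maps. Their equivalence is a motivic counterpart of the comparison between character sheaves \cite{L2} and the admissible complexes of \cite{L1}.

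\subsection{Applications to representation varieties}\label{s:applications}

A \emph{branched surface} is a connected space obtained from finitely many circles and compact surfaces, orientable or not, by attaching each boundary component to one of the circles by a map of arbitrary degree. Their fundamental groups include:
\begin{itemize}
\item surface groups and Fuchsian groups;
\item the torus knot groups $\langle a,b\mid a^m=b^n\rangle$;
\item the groups $\langle a,x\mid xa^mx^{-1}=a^n\rangle$, and more generally all generalized Baumslag--Solitar groups.
\end{itemize}

\begin{thm}[Section \ref{s:rep}]\label{t:C}
Let $K$ be a branched surface, let $a_1,\dots,a_k$ be some of its circles ($k\geq0$), and let $C_1,\dots,C_k\subset G$ be any conjugacy classes. Then the variety
$$\{\rho\in\Hom(\pi_1K,G):\rho(a_i)\in C_i\text{ for }1\leq i\leq k\}$$
is Tate. In particular it satisfies the conclusions of Corollary \ref{c:cycles}.
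\end{thm}

The closest earlier results concern unbranched surfaces. The Hodge--Tate property was proved by Shende \cite{Sh} for twisted $\mathrm{GL}_n$-character varieties, and by Mellit \cite{Me} for generic semisimple classes in $\mathrm{GL}_n$. For general $G$ and generic regular semisimple classes it was conjectured in \cite{GKNW} and proved by Su \cite[Theorem 5.7]{Su}. Point counts for closed orientable surfaces and general $G$ are given in \cite{BK}. For torus knots, motives have been computed in low rank \cite{GM}.

\subsection{Methods}

\subsubsection{The trace of the Hecke category}
Character sheaves form the categorical trace, or dually the center, of the Hecke category \cite{BN,BFO}, with $\Ch$ as the universal trace. This is applied to character varieties in \cite{BGN}. The concrete consequence we need goes back to Ginzburg \cite{Gi} and Mirkovi\'c--Vilonen \cite{MV}: an equivariant object is a summand of the trace of its own horocycle transform. The splitting comes from a nonzero Euler number, so it exists for motives.

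Convolution in $\cH(G)$ is computed by the method of Deodhar \cite{De}. Compare the stratified Tate motives of \cite{SW}, and the combination of the horocycle transform with cell decompositions in \cite{Me}.

\subsubsection{Transversal slices}
The main point is that the orbit map $G\to G$, $x\mapsto xgx^{-1}$, is admissible for every $g$. We first use parabolic induction to show that admissibility survives restriction to a fiber of $G\to T/W$. Such a fiber is a finite union of conjugacy classes, and we argue by descending induction on their dimension.

For each class we use a slice of Sevostyanov \cite{S1,S2}. It is built from Bruhat cells, meets the class in a finite nonempty set, and misses all classes of smaller dimension. Since the intersection is finite, no unknown motive enters the induction. We do not use the classification of character sheaves.

\begin{rmk}
We make no claim about integral coefficients, affine pavings, or the GIT quotients of the varieties in Theorem \ref{t:C}. Our arguments are independent of type. However, the theorem we quote from \cite{S2} is proved case by case, with a computer in the exceptional types.
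\end{rmk}

\subsection{Assumptions and notation}

A variety is a reduced separated scheme of finite type over $\C$. Fiber products carry the reduced structure. A \emph{coset} in a torus, or in $\NT$, is a translate of a subtorus. As a variety it is again a torus.

We write $\DM(Y)$ for the cocomplete category of rational motives over $Y$, with its six operations \cite{Ay,CD}. We write $K\sim K'$ if $K$ and $K'$ are isomorphic up to a shift and a Tate twist. A subcategory of the form $\langle-\rangle$ is closed under colimits and direct summands. Convolution on $G$ is denoted $K*K'$.

The object $[X]=[X]_{\mathrm{pt}}$ is compact, and is dual to the motive with compact support $M^c(X)$. By \cite{Ne}, a compact object of $\langle\Q\rangle$ lies in the thick subcategory generated by the $\Q(n)$. Hence $X$ is Tate if and only if $[X]\in\langle\Q\rangle$.

The root system of $(G,T)$ is $\Phi$. For a $G$-space $X$ and a $W$-stable locally closed subset $\Omega\subset T$, we let $X_\Omega$ be the preimage of $\Omega/W$ under $X\to G\to T/W$.

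\section{The toric Hecke category and its trace}

In this section we prove that conditions (1) and (2) of Theorem \ref{t:B} are equivalent, and record the first permanence properties of admissible spaces.

\subsection{Background}

The functors $f^*$, $f_!$ and $\otimes$ preserve colimits and twists, and satisfy base change and the projection formula. We also use the following standard facts \cite{Ay,CD}.
\begin{itemize}
\item For $X'\subset X$ closed there is a triangle $[X\setminus X']_Y\to[X]_Y\to[X']_Y$.
\item We have $[X\times\A^n]_Y\sim[X]_Y$.
\item For $p$ smooth of relative dimension $d$, the left adjoint of $p^*$ is $p_\sharp=p_!(d)[2d]$.
\item Rational motives satisfy descent for smooth surjections.
\end{itemize}

\begin{lemma}\label{l:basic}
Let $X\to Y$ be a morphism, and let $\cD\subset\DM(Y)$ be of the form $\langle-\rangle$. Say that a subvariety of $X$ belongs to $\cD$ if its motive over $Y$ does.
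\begin{enumerate}
\item If $X'\subset X$ is closed and two of $X$, $X'$, $X\setminus X'$ belong to $\cD$, so does the third. If $X$ belongs to $\cD$, so does any open and closed subset.
\item If $X_1,\dots,X_n\subset X$ are closed and every intersection of one or more of them belongs to $\cD$, so does their union.
\item If $F$ is Tate, then $[X\times F]_Y\in\langle[X]_Y\rangle$. Every linear algebraic group is Tate.
\item If $X'\to X$ is a torsor under a linear algebraic group $H$, then $[X]_Y\in\langle[X']_Y\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the localization triangle and closure under summands. Part (2) follows from (1) by induction on $n$.

The first claim of (3) is the K\"unneth formula. By the Levi and Bruhat decompositions, a linear algebraic group is stratified by varieties $\A^a\times\Gm^b$, which gives the second.

For (4), the \v Cech nerve of $X'\to X$ has terms $p_n:X'\times H^n\to X$. By descent, $\Q_X$ is the colimit of the objects $p_{n\sharp}\Q\sim[X'\times H^n]_X$. These lie in $\langle[X']_X\rangle$ by (3). Now push forward to $Y$.
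\end{proof}

\begin{lemma}\label{l:toric}
Toric motives are preserved by tensor products, and by $h_!$ and $h^*$ for every morphism $h$ between tori.
\end{lemma}

\begin{proof}
A morphism between tori is a translate of a homomorphism. So a fiber product of tori over a torus is a finite, possibly empty, disjoint union of tori. The claims can be checked on generators, where they follow by base change.
\end{proof}

\subsection{The toric Hecke category}

Let $\nu_1,\dots,\nu_m:S\to\NT$ be morphisms from one torus $S$. We let $H(\nu_1,\dots,\nu_m)\in\DM(G)$ be the motive of
$$U^{m+1}\times S\longrightarrow G,\qquad(u_0,\dots,u_m,z)\longmapsto u_0\,\nu_1(z)\,u_1\cdots\nu_m(z)\,u_m .$$
By definition $\cH(G)=\langle H(\nu)\rangle$.

We will often change variables in the following way. Suppose a factor with values in $U$, depending only on the other variables, stands next to a free variable $u_i$. Then it can be \emph{absorbed} by translating $u_i$. A variable ranging over an affine space which no longer occurs contributes only a shift and a twist.

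\begin{prop}\label{p:hecke}\
\begin{enumerate}
\item Each $H(\nu_1,\dots,\nu_m)$ lies in $\cH(G)$. In particular $\cH(G)$ is closed under convolution.
\item Let $\Xi\subset\NT$ be a finite disjoint union of cosets such that $U\Xi U$ is locally closed. Then $[U\Xi U]_G\in\cH(G)$.
\item For every morphism $\nu':S'\to\NT$ from a torus, $\nu'^*\cH(G)\subset\cT(S')$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is proved in Appendix \ref{a:convolution}.

For (2), the intersection of $U\Xi U$ with a Bruhat cell is a disjoint union of closed pieces, one for each coset of $\Xi$ in that cell. So we may assume $\Xi$ is a single coset in $\dot wT$. Then $U\times\Xi\times U\to U\Xi U$ is a trivial bundle whose fiber is the affine space $U\cap\dot wU\dot w^{-1}$.

For (3), let $\nu:S\to\dot wT$. The equation $u\nu(z)u'=\nu'(z')$ forces $\nu(z)=\nu'(z')$. Its solutions $(u,u')$ are then parametrized by $u\in U\cap\dot wU\dot w^{-1}$. Hence $\nu'^*H(\nu)\sim[S\times_{\NT}S']_{S'}$, which is toric.
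\end{proof}

\subsection{The horocycle criterion}

Let $\Ut=G\times^BU\to G$ be the Springer map, and let $\delta=[\{1\}]_G$ be the unit for convolution. The next lemma is proved in Appendix \ref{a:springer}.

\begin{lemma}\label{l:springer}
Up to a shift and a twist, $\delta$ is a direct summand of $[\Ut]_G$.
\end{lemma}

\begin{thm}\label{t:horocycle}
A $G$-space $X$ is admissible if and only if $\Av[X]_G\in\cH(G)$.
\end{thm}

\begin{proof}
For the forward direction it is enough to show that $\Av\Ch H(\nu)\in\cH(G)$. This is the motive of the map
$$(u_0,u_1,u_2,u_3,x,z)\longmapsto u_0\,x\,u_1\nu(z)u_2\,x^{-1}u_3 .$$
Stratify by the Bruhat cell containing $x$, and write $x=v\dot wtv'$ with $v,v'\in U$ in the usual coordinates on that cell. The factors $v^{\pm1}$ and $v'^{\pm1}$ can all be absorbed. So the stratum contributes $H(\dot wt,\nu,(\dot wt)^{-1})$, formed over the torus $T\times S$, up to shift and twist. This lies in $\cH(G)$ by Proposition \ref{p:hecke}(1).

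Conversely, suppose $\Av[X]_G\in\cH(G)$. Let $X'=G\times U\times X$, mapping to $G$ by $(x,u,p)\mapsto xuf(p)x^{-1}$. The identity
$$x\,uf(p)u'\,x^{-1}=(xu'^{-1})\,(u'u)f(p)\,(xu'^{-1})^{-1}$$
shows that $[X']_G\sim\Ch\Av[X]_G\in\cC(G)$. The map
$$X'\longrightarrow\Ut\times X,\qquad(x,u,p)\longmapsto([x,u],\,x\cdot p)$$
is a $B$-torsor. Since $f$ is equivariant, it is a map over $G$, where $\Ut\times X$ maps to $G$ by multiplication. By Lemma \ref{l:basic}(4), $[\Ut]_G*[X]_G\in\cC(G)$. By Lemma \ref{l:springer}, $[X]_G=\delta*[X]_G$ is a summand of this up to shift and twist.
\end{proof}

\begin{cor}\label{c:permanence}
Let $X$ be an admissible $G$-space.
\begin{enumerate}
\item If $X'$ is admissible, so is $X\times X'$, mapping to $G$ by multiplication.
\item If $Z\to G$ is a morphism with $[Z]_G\in\cH(G)$, then $X\times_GZ$ is Tate.
\item Let $A=G/[G,G]$ and let $A'\subset A$ be a coset. Then $X\times_AA'$ is admissible.
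\end{enumerate}
\end{cor}

\begin{proof}
(1) For $v\in U$ we have $vf'(p')=f'(v\cdot p')v$. Hence $\Av[X]_G*\Av[X']_G\sim\Av[X\times X']_G$, and Proposition \ref{p:hecke}(1) applies.

(2) We show that the pushforward of $[X]_G\otimes K$ to a point lies in $\langle\Q\rangle$ for all $K\in\cH(G)$. For $K=H(\nu)$ this pushforward is the motive of $\{(p,u,z,u'):f(p)=u\nu(z)u'\}$. That is also the pushforward to a point of $\nu^*\Av[X]_G$, which is toric by Proposition \ref{p:hecke}(3).

(3) The preimage $G'\subset G$ of $A'$ is stable under $U\times U$. Therefore $\Av[X\times_AA']_G=\Av[X]_G\otimes[G']_G$. Moreover $H(\nu)\otimes[G']_G$ is the direct sum of the $H(\nu|_{S_j})$, where the $S_j$ are the components of $S\times_AA'$.
\end{proof}

\begin{exmp}
Let $G=\mathrm{SL}_2$ and $g=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and consider the orbit map $x\mapsto xgx^{-1}$. If $c$ is the lower left entry of $x$, then the lower left entry of $xgx^{-1}$ is $-c^2$. Over the open Bruhat cell we therefore meet a double cover of $\dot wT$. This is why Definition \ref{d:main} allows all morphisms from tori, and not only embeddings.
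\end{exmp}

\section{Admissibility and the Jordan decomposition}

In this section we show that an admissible space stays admissible when the semisimple part of its image in $G$ is confined to a union of cosets.

\subsection{Parabolic restriction and induction}

For $t\in T$ let $\Phi_t=\{\alpha\in\Phi:\alpha(t)=1\}$, the root system of $Z_G(t)^\circ$. For a Levi subgroup $L\supset T$ with roots $\Phi_L$, put
$$I_L=\{t\in T:\Phi_t\cap\Phi_L\text{ spans }\Q\Phi_L\},\qquad T_L=\{t\in I_L:\Phi_t\subset\Phi_L\}.$$
The set $I_L$ is a finite union of cosets of $Z(L)^\circ$. The loci $\{\operatorname{rank}\Phi_t\geq r\}$ are closed. The locus $\{\operatorname{rank}\Phi_t=r\}$ is the disjoint union of its closed subsets $T_L$, for $L$ of semisimple rank $r$. Thus the sets $WT_L$ stratify $T$, where $L$ runs over standard Levi subgroups up to conjugacy.

Fix a standard parabolic $P=LV$ with unipotent radical $V$. Let $L^\reg\subset L$ be the open set where $1-\Ad(l)$ is invertible on $\mathfrak g/\mathfrak l$. An element of $L$ with semisimple part $t\in T$ lies in $L^\reg$ exactly when $\Phi_t\subset\Phi_L$. The following is standard; compare \cite[\S3]{L1}.

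\begin{lemma}\label{l:levi}\
\begin{enumerate}
\item The map $V\times L^\reg\to VL^\reg$, $(v,l)\mapsto vlv^{-1}$, is an isomorphism.
\item Let $\Omega\subset T$ be closed and $W$-stable, and put $\Theta=\Omega\cap T_L$. For any $G$-space $X$, the action map $G\times f^{-1}(L_\Theta)\to X_{W\Theta}$ is an $N_G(L)$-torsor.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by induction along the lower central series of $V$, since $1-\Ad(l)$ is invertible on each graded piece.

Part (2) is obtained by base change from the case $X=G$. The conjugation map $G\times^{N_G(L)}L^\reg\to G$ is \'etale, by the definition of $L^\reg$. If $t\in W\Theta$ and $\Phi_t\subset\Phi_L$, then comparing ranks gives $t\in\Theta$. So the preimage of $G_{W\Theta}$ is $G\times^{N_G(L)}L_\Theta$.

This preimage surjects onto $G_{W\Theta}$, because an element with semisimple part $t\in\Theta$ lies in $Z_G(t)^\circ\subset L$. It also injects, because an element $l\in L_\Theta$ determines $L$ as the centralizer of the connected center of $Z_G(l_s)^\circ$. A bijective \'etale map of complex varieties is an isomorphism.
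\end{proof}

\begin{lemma}\label{l:resind}\
\begin{enumerate}
\item If $X$ is an admissible $G$-space, then $f^{-1}(P)\to P\to L$ is an admissible $L$-space.
\item Let $f:Y\to L$ be an admissible $L$-space with image in $L^\reg$. Then $G\times Y$, mapping to $G$ by $(x,y)\mapsto xf(y)x^{-1}$, is an admissible $G$-space.
\end{enumerate}
\end{lemma}

\begin{proof}
Subscripts indicate the group for which a construction is made.

(1) Let $r:\DM(G)\to\DM(L)$ be restriction to $P$ followed by $!$-pushforward. Since $U\subset P$ and $U=V\rtimes(U\cap L)$, we have $r\Av_G[X]_G\sim\Av_L[f^{-1}(P)]_L$. For the same reason $rH_G(\nu)\sim H_L(\nu)$ if $\nu$ lands in $L$, and $rH_G(\nu)=0$ otherwise. Now apply Theorem \ref{t:horocycle} to $G$ and to $L$.

(2) Let $i:\DM(L)\to\DM(G)$ be the functor $K\mapsto\Ch_G([V]_G*K)$, where $K$ is extended by zero. The object $i\Ch_LH_L(\nu)$ is the motive of the map with formula
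$$x\,v\,l\,u\,\nu(z)\,u'\,l^{-1}x^{-1},\qquad x\in G,\ v\in V,\ l\in L,\ u,u'\in U\cap L .$$
Replace $x$ by $xl$ and $v$ by $l^{-1}vl$, and then move $u'$ to the left as in the proof of Theorem \ref{t:horocycle}. This gives $i\Ch_LH_L(\nu)\sim[L]\otimes\Ch_GH_G(\nu)$. Hence $i\,\cC(L)\subset\cC(G)$.

Finally, $i[Y]_L$ is the motive of $(x,v,y)\mapsto xvf(y)x^{-1}$. By Lemma \ref{l:levi}(1) we may change variables so that $vf(y)$ becomes $vf(y)v^{-1}$. Replacing $x$ by $xv$ then gives $i[Y]_L\sim[G\times Y]_G$.
\end{proof}

\subsection{Restricting the semisimple part}

\begin{prop}\label{p:restrict}
Let $X$ be an admissible $G$-space and let $\Omega\subset T$ be a $W$-stable finite union of cosets. Then $X_\Omega$ is admissible.
\end{prop}

\begin{proof}
We use induction on $\dim G$. It suffices to treat each stratum $X_{\Omega\cap WT_L}$.

Suppose first that $L\neq G$, and put $\Theta=\Omega\cap T_L$. Then $\Theta$ is a difference of two finite unions of cosets, both stable under the Weyl group of $L$. By Lemma \ref{l:resind}(1) and the inductive hypothesis, $f^{-1}(VL_\Theta)$ is an admissible $L$-space. By Lemma \ref{l:levi}(1) it is isomorphic over $L$ to $V\times f^{-1}(L_\Theta)$. So $f^{-1}(L_\Theta)$ is an admissible $L$-space, and $G\times f^{-1}(L_\Theta)$ is an admissible $G$-space by Lemma \ref{l:resind}(2). Lemmas \ref{l:levi}(2) and \ref{l:basic}(4) now show that $X_{W\Theta}=X_{\Omega\cap WT_L}$ is admissible.

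Apply this with $\Omega=T$. Since $X$ itself is admissible, so is the remaining closed stratum $X_{T_G}$.

It remains to treat $\Omega\cap T_G$. Recall that $T_G=I_G$ is a finite union of cosets of $Z(G)^\circ$. So $\Omega\cap T_G$ is a finite union of sets $\Omega'=W\cdot tS$, with $S$ a subtorus of $Z(G)^\circ$. An intersection of such sets is a finite disjoint union of such sets. By Lemma \ref{l:basic}(2) we may therefore consider a single $\Omega'$.

Let $a:G\to A=G/[G,G]$ be the projection and let $A'=a(tS)$. The map $a:T_G\to A$ is finite, so $\Omega''=T_G\cap a^{-1}(A')$ is a finite disjoint union of cosets of $S$. Hence $\Omega'$ is open and closed in $\Omega''$. The space $X_{\Omega''}=X_{T_G}\times_AA'$ is admissible by Corollary \ref{c:permanence}(3). So is its open and closed subset $X_{\Omega'}$.
\end{proof}

\section{Conjugacy classes and commuting families}

We now prove that orbit maps are admissible, first for one conjugacy class and then in families. Theorems \ref{t:A} and \ref{t:B} will follow.

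\subsection{Transversal slices}

The following slices generalize Steinberg's cross-section; see also \cite{HL}. Their existence for every class rests on the work of Lusztig \cite{L3,L4}.

\begin{thm}[Sevostyanov \cite{S1,S2}]\label{t:slice}
Let $C\subset G$ be a conjugacy class. There exist a subvariety $\Sigma\subset G$, a closed connected subgroup $N\subset U$, and a finite disjoint union of cosets $\Xi\subset\NT$, with the following properties.
\begin{enumerate}
\item The set $U\Xi U$ is a subvariety of $G$, and conjugation $N\times\Sigma\to U\Xi U$ is an isomorphism.
\item The intersection $\Sigma\cap C$ is finite and nonempty.
\item No conjugacy class of dimension less than $\dim C$ meets $\Sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how to read this off from \cite{S2}. Let $G$ be semisimple. To an element $s\in W$, Section 3 of that paper attaches a system of positive roots, which after conjugation we may take to be that of $B$. The roots fixed by $s$ are those of a standard Levi subgroup. Let $M$ be its derived group, and let $N$ be the unipotent radical of the corresponding parabolic. Let $Z$ be the group generated by $M$ and $Z_T(\dot s)$, and put
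$$\Sigma=\dot sZN_s,\qquad N_s=N\cap\dot s^{-1}N^-\dot s .$$
By \cite[Propositions 2.1 and 2.2]{S1}, conjugation $N\times\Sigma\to N\dot sZN$ is an isomorphism of varieties, and $\Sigma$ is transversal to all conjugacy classes. The main theorem of \cite{S2} says that, for any class $C$, the choices can be made so that $\Sigma$ meets $C$ and $\operatorname{codim}\Sigma=\dim C$. Together with transversality this gives (2) and (3).

For (1), put $\Xi=\dot s\,(Z\cap\NT)$. The element $\dot s$ normalizes $U\cap M$, and $U=N(U\cap M)$. So the Bruhat decomposition of $M$ gives $N\dot sZN=U\Xi U$.

If $G$ is reductive, write $C=zC'$ with $z$ central and $C'$ a class of $[G,G]$. Then multiply the $\Sigma$ and $\Xi$ attached to $C'$ by $z$.
\end{proof}

For $g\in G$ let $E_g$ be the $G$-space $G\to G$, $x\mapsto xgx^{-1}$, with $G$ acting by left translation. Up to isomorphism it depends only on the class of $g$.

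\begin{thm}\label{t:orbit}
The $G$-space $E_g$ is admissible for every $g\in G$.
\end{thm}

\begin{proof}
Let $C$ be the class of $g$, and let $F$ be the fiber of $G\to T/W$ containing it. Then $F$ is a finite union of conjugacy classes. By descending induction we may assume that $E_{g'}$ is admissible whenever $g'\in F$ has a class of dimension greater than $\dim C$.

Take $\Sigma,N,\Xi$ as in Theorem \ref{t:slice}. Let $X=G\times\Sigma$, with $f(x,\sigma)=x\sigma x^{-1}$. By property (1) of the slice, $[X]_G\sim\Ch[U\Xi U]_G$. So $X$ is admissible by Proposition \ref{p:hecke}(2), and $f^{-1}(F)$ is admissible by Proposition \ref{p:restrict}.

Let $C'\subset F$ be a class with $\dim C'>\dim C$, and let $g'\in C'$. The fiber $f^{-1}(g')$ is isomorphic to $\{y\in G:yg'y^{-1}\in\Sigma\}$. By property (1) again,
$$N\times f^{-1}(g')\simeq\{y\in G:yg'y^{-1}\in U\Xi U\}=E_{g'}\times_GU\Xi U .$$
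The right side is Tate, by the inductive hypothesis and Corollary \ref{c:permanence}(2). As $N$ is an affine space, $f^{-1}(g')$ is Tate. The action map $G\times f^{-1}(g')\to f^{-1}(C')$ is a $Z_G(g')$-torsor. By Lemma \ref{l:basic}(3) and (4) we obtain
$$[f^{-1}(C')]_G\in\langle[E_{g'}]_G\rangle\subset\cC(G).$$

Remove these subsets $f^{-1}(C')$ from $f^{-1}(F)$ one at a time, in order of decreasing $\dim C'$. Each is open in what remains, so the final remainder $X'$ is admissible. By property (3), $X'$ lies over classes of dimension exactly $\dim C$. Each of these classes is closed in their union. Hence $f^{-1}(C)$ is open and closed in $X'$, and is admissible.

By property (2), $f^{-1}(C)=G\times(\Sigma\cap C)$ is a nonempty finite disjoint union of copies of $E_g$. So $E_g$ is admissible.
\end{proof}

\subsection{Commuting families}

The composite of a commuting family with a morphism of tori is again a commuting family. In particular this holds for its restriction to a coset.

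\begin{prop}\label{p:family}
For every commuting family $\gamma:S\to G$, the $G$-space $G\times S\to G$, $(x,z)\mapsto x\gamma(z)x^{-1}$, is admissible.
\end{prop}

\begin{proof}
We use induction on $\dim S$, for all groups at once. Write $\gamma(z)=\phi(z)g$. The torus $\phi(S)$ lies in a maximal torus of $Z_G(g_s)^\circ$, and that torus contains $g_s$. After conjugating, we may thus assume that $t(z)=\phi(z)g_s$ lies in $T$ for all $z$. Then $\gamma(z)=t(z)g_u$ is the Jordan decomposition.

Let $\Phi_0=\bigcap_z\Phi_{t(z)}$ and $S^\circ=\{z:\Phi_{t(z)}=\Phi_0\}$. The complement of $S^\circ$ is a finite, possibly empty, union of cosets of smaller dimension. By induction and Lemma \ref{l:basic}(2), $G\times(S\setminus S^\circ)$ is admissible. It remains to treat $G\times S^\circ$.

Let $L$ be the Levi subgroup with roots $\Phi\cap\Q\Phi_0$. Conjugating again, we may assume it is standard. The roots in $\Phi_0$ are trivial on $\phi(S)$, so $\phi(S)\subset Z(L)^\circ$. For $z\in S^\circ$ we have $\gamma(z)\in Z_G(t(z))^\circ\subset L$. Hence $g\in L$ and $\gamma(S^\circ)\subset L^\reg$.

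The $L$-space $\phi:S\to L$, with trivial action, is admissible by Theorem \ref{t:horocycle}. By Theorem \ref{t:orbit} for $L$ and Corollary \ref{c:permanence}(1), the $L$-space
$$L\times S\to L,\qquad(l,z)\mapsto lgl^{-1}\phi(z)=l\gamma(z)l^{-1}$$
is admissible. Its closed subset $L\times(S\setminus S^\circ)$ is admissible by induction, so $L\times S^\circ$ is too. By Lemma \ref{l:resind}(2), $G\times L\times S^\circ$ is an admissible $G$-space. It is an $L$-torsor over $G\times S^\circ$ via $(x,l,z)\mapsto(xl,z)$, and Lemma \ref{l:basic}(4) finishes the proof.
\end{proof}

We will need to keep track of the parameter $z$.

\begin{cor}\label{c:parameter}
Let $\gamma:S\to G$ be a commuting family and let $\iota:S\to A$ be a homomorphism of tori. Then $G\times S\to G\times A$, $(x,z)\mapsto(x\gamma(z)x^{-1},\iota(z))$, is an admissible $(G\times A)$-space.
\end{cor}

\begin{proof}
Its product with $A$ is the space of Proposition \ref{p:family} for the commuting family $(\gamma,\iota)$ in $G\times A$. Apply Lemma \ref{l:basic}(4).
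\end{proof}

In the other direction, every $G$-space is built from its restrictions to commuting families.

\begin{lemma}\label{l:generate}
For every $G$-space $X$, the motive $[X]_G$ lies in $\cD=\langle\Ch(\gamma_!\gamma^*[X]_G)\rangle$, where $\gamma$ runs over all commuting families.
\end{lemma}

\begin{proof}
The generator attached to $\gamma:S\to G$ is $[G\times(X\times_GS)]_G$. Stratify $X$ by the subsets $X_{WT_L}$. By Lemmas \ref{l:levi}(2) and \ref{l:basic}(4), it is enough to show that $G\times f^{-1}(L_{T_L})$ belongs to $\cD$ for each $L$.

Let $S=Z(L)^\circ$. We have $L_{T_L}=L_{I_L}\cap L^\reg$. The group $L\times S$, acting by conjugation and translation, has finitely many orbits on $L_{I_L}$. So we may replace $L_{T_L}$ by $O\cap L^\reg$, where $O$ is the orbit of some $g\in L$.

Put $\gamma(z)=zg$ and $S^\circ=\gamma^{-1}(L^\reg)$. The orbit map $L\times S\to O$ is a torsor under the stabilizer of $g$. Its pullback to $f^{-1}(O\cap L^\reg)$ is $L\times(X\times_GS^\circ)$. By Lemma \ref{l:basic}(3) and (4), it suffices that $G\times(X\times_GS^\circ)$ belong to $\cD$. This follows from Lemma \ref{l:basic}(1) and (2), since $S\setminus S^\circ$ is a finite union of cosets.
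\end{proof}

\subsection{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:B}]
Conditions (1) and (2) are equivalent by Theorem \ref{t:horocycle}.

Assume (3). Then each $\Ch(\gamma_!\gamma^*[X]_G)$ lies in the category generated by the objects $\Ch[S']_G$, where $S'\to S$ is a morphism of tori. These lie in $\cC(G)$ by Proposition \ref{p:family}. Lemma \ref{l:generate} now gives (1).

To see that (1) implies (3), we must show that $\gamma^*\Ch H(\nu)$ is toric for every $\nu:S'\to\NT$. This is the motive over $S$ of
$$Z=\{(x,u,u',z',z):u\,\nu(z')\,u'=x^{-1}\gamma(z)x\}.$$
Let $X_\gamma$ be the admissible $(G\times S)$-space of Corollary \ref{c:parameter} with $\iota=\mathrm{id}$. Inverting $x,u,u'$ identifies $[Z]_{S'\times S}$ with $(\nu\times\mathrm{id})^*\Av[X_\gamma]_{G\times S}$. This is toric by Theorem \ref{t:horocycle} and Proposition \ref{p:hecke}(3), applied to the group $G\times S$. By Lemma \ref{l:toric}, so is its pushforward $[Z]_S$.

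Finally, the pushforward of $\Ch H(\nu)$ to a point is $[G\times U\times S'\times U]\in\langle\Q\rangle$. So an admissible space is Tate. Its fibers are Tate by (3), applied with $S$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Let $Y_\uw\to G$ be the $G$-space with fibers $Y_\uw(g)$. Consider the map
$$G\times Bw_1B\times\dots\times Bw_rB\longrightarrow Y_\uw$$
sending $(x,h_1,\dots,h_r)$ to the element $g=xh_1\cdots h_rx^{-1}$ and the flags $xh_1\cdots h_iB$, for $0\leq i\leq r$. It is a $B^r$-torsor. The motive of its source is $\Ch([Bw_1B]_G*\dots*[Bw_rB]_G)$, which lies in $\cC(G)$ by Proposition \ref{p:hecke}. So $Y_\uw$ is admissible, and its fibers are Tate by Theorem \ref{t:B}. The variety $\overline Y_\uw(g)$ is stratified by the $Y_{\underline v}(g)$ with $v_i\leq w_i$, so it is Tate as well.

If $g\in C$, then $E_g\to C$ is a $Z_G(g)$-torsor. So $C$ is admissible by Theorem \ref{t:orbit}. Now apply Corollary \ref{c:permanence}(2) with $Z=BwB$.
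\end{proof}

\section{Representation varieties of branched surfaces}\label{s:rep}

In this section we prove Theorem \ref{t:C}. A sphere with holes is handled by convolution. The gluing of such spheres is then handled by condition (3) of Theorem \ref{t:B}.

\subsection{Spheres with holes}

\begin{prop}\label{p:sphere}
Let $\gamma_1,\dots,\gamma_n:S\to G$ be commuting families, and let
$$D=\Big\{(x_1,\dots,x_n,z)\in G^n\times S:\prod_{j=1}^nx_j\gamma_j(z)x_j^{-1}=1\Big\}.$$
Then $[D]_S$ is toric.
\end{prop}

\begin{proof}
Let $A=S^n$, and let $\iota_j:S\to A$ be the inclusion of the $j$th factor. Corollary \ref{c:parameter} attaches an admissible $(G\times A)$-space to each pair $(\gamma_j,\iota_j)$. By Corollary \ref{c:permanence}(1) their product $X$ is admissible. The variety $D$ is the pullback of $X$ along $z\mapsto(1,(z,\dots,z))$, which is a commuting family in $G\times A$. Apply Theorem \ref{t:B}(3).
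\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{t:C}]
Cut the surfaces of $K$ along interior simple closed curves, and add these curves to the list of circles. A one-sided curve gives a boundary component attached with degree two. In this way we may assume that each surface is a sphere with at least one hole.

Let $a_1,\dots,a_m$ be the circles. Number the boundary components $1,\dots,n$, and say that the $j$th is attached to $a_{i(j)}$ with degree $e_j$. Choose a base point on each circle and in each surface. By van Kampen's theorem, the fundamental groupoid on these points is generated by the loops $a_i$ and by one path $x_j$ for each boundary component. There is one relation
\begin{equation}\label{e:relation}
\prod_{j\in J}x_j\,a_{i(j)}^{e_j}\,x_j^{-1}=1
\end{equation}
for each surface, where $J$ is the ordered set of its boundary components.

Let $R\subset G^m\times G^n$ be the variety of solutions $(a,x)$ of these equations with $a_i\in C_i$ for $i\leq k$. Choosing a maximal tree identifies $R$ with the product of the variety in the theorem and a power of $G$. By Lemma \ref{l:basic}(4) it is enough to show that $R$ is Tate.

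The group $G^m$ acts on $R$ by $a_i\mapsto h_ia_ih_i^{-1}$ and $x_j\mapsto x_jh_{i(j)}^{-1}$. So the projection $R\to G^m$ makes $R$ a $G^m$-space. We check condition (3) of Theorem \ref{t:B} for the group $G^m$.

Let $\gamma=(\gamma_1,\dots,\gamma_m):S\to G^m$ be a commuting family, with $\gamma_i(z)=\phi_i(z)g_i$. The semisimple parts of the $\gamma_i(z)$ lie in a single maximal torus of $G$, and this torus meets each conjugacy class in a finite set. So $\gamma_i^{-1}(C_i)$ is a finite union of fibers of $\phi_i$. The locus where $\gamma_i(z)\in C_i$ for all $i\leq k$ is therefore a finite disjoint union of cosets, and $R\times_{G^m}S$ lies over it.

Each power $\gamma_i^e$ is a commuting family, and each variable $x_j$ occurs in only one of the relations \eqref{e:relation}. Over each of the cosets just found, $R\times_{G^m}S$ is thus a fiber product of varieties as in Proposition \ref{p:sphere}, one for each surface. Its motive is toric by Lemma \ref{l:toric}. So $R$ is admissible, and hence Tate.
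\end{proof}

\appendix
\section{Proofs}

We collect here three standard arguments in the form in which they were used above.

\subsection{Convolution in the toric Hecke category}\label{a:convolution}

\begin{proof}[Proof of Proposition \ref{p:hecke}(1)]
The convolution $H(\nu)*H(\nu')$ is, up to shift and twist, the object $H(\nu,\nu')$ formed over the product of the two tori. So it suffices to prove the first claim.

Since $S$ is connected, each $\nu_j$ lands in one component $\dot w_jT$. We use induction on $m$, and for fixed $m\geq2$ on the length $\ell(w_2)$. The case $m=1$ holds by definition. If $w_2=1$, then $\nu_2(z)$ normalizes $U$, so $u_1$ can be moved past it and absorbed into $u_2$. This gives $H(\nu_1,\nu_2,\dots)\sim H(\nu_1\nu_2,\nu_3,\dots)$.

Otherwise choose a simple reflection $s=s_\alpha$ with $\ell(sw_2)<\ell(w_2)$. Choose root homomorphisms $x_{\pm\alpha}$ and a representative $\dot s$ so that the $\mathrm{SL}_2$ identity
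\begin{equation}\label{e:sl2}
x_\alpha(c)\,\dot s=x_{-\alpha}(c^{-1})\,\alpha^\vee(c)\,x_\alpha(-c^{-1})\qquad(c\neq0)
\end{equation}
holds. Write $\nu_2=\dot s\nu_2'$. Let $U^\alpha$ be the unipotent radical of the minimal parabolic of $\alpha$, and write $u_1=x_\alpha(c)\,\dot sv\dot s^{-1}$ with $c\in\A^1$ and $v\in U^\alpha$. Then
$$\nu_1u_1\nu_2=\nu_1\,x_\alpha(c)\dot s\,v\,\nu_2' .$$
The root $(sw_2)^{-1}\alpha$ is positive. So a factor $x_\alpha(c')$ inserted after $v$ can be moved past $\nu_2'$ and absorbed into $u_2$. Up to shift and twist we may therefore let $v$ range over all of $U$. There are now two cases.

If $w_1\alpha$ is positive, then $x_\alpha(c)$ can be moved past $\nu_1$ and absorbed into $u_0$. We obtain $H(\nu_1\dot s,\nu_2',\nu_3,\dots)$.

If $w_1\alpha$ is negative, we stratify by $c$. The locus $c=0$ gives $H(\nu_1\dot s,\nu_2',\nu_3,\dots)$. On the locus $c\neq0$ we apply \eqref{e:sl2}. Its first factor moves past $\nu_1$ and is absorbed into $u_0$, and its last factor is absorbed into $v$. This leaves $H(\nu_1\alpha^\vee,\nu_2',\nu_3,\dots)$, formed over the torus $S\times\Gm$.

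In every case $\ell(w_2)$ has dropped by one, which completes the induction.
\end{proof}

\subsection{Splitting the Springer motive}\label{a:springer}

\begin{proof}[Proof of Lemma \ref{l:springer}]
Let $d=\dim\cB$. The variety $\Ut$ is smooth, and is proper over $G$. Its fiber over $1$ is $\cB$, embedded with normal bundle $G\times^B\operatorname{Lie}U\simeq T^*\cB$. Consider the composite
$$\delta(-d)[-2d]\longrightarrow[\cB]_G(-d)[-2d]\longrightarrow[\Ut]_G\longrightarrow[\cB]_G\longrightarrow\delta(-d)[-2d].$$
The four maps are pullback from a point, the Gysin map, restriction, and the trace map. By the self-intersection formula, the middle two compose to multiplication by $c_d(T^*\cB)$. The whole composite is therefore the scalar $\deg c_d(T^*\cB)=(-1)^d|W|$, which is invertible.
\end{proof}

\subsection{Cycles on Tate varieties}\label{a:cycles}

\begin{proof}[Proof of Corollary \ref{c:cycles}]
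The argument applies to any Tate variety $X$; for linear varieties the statement is due to Totaro \cite{To}. The first claim follows by applying the Hodge realization \cite{Hu}.

For the second, let $M=M^c(X)$, so that $\CH_i(X)=\Hom(\Q(i)[2i],M)$. The Chow weight structure of \cite{Bo} restricts to mixed Tate motives, where its heart consists of finite sums of objects $\Q(j)[2j]$. The motive $M$ has weights $\geq0$. So there are triangles
$$M_0\to M\to M_{\geq1},\qquad M_1[1]\to M_{\geq1}\to M_{\geq2},$$
with $M_0,M_1$ in the heart and $M_{\geq k}$ of weights $\geq k$.

Consider the homological functors $\Hom(\Q(i)[2i],-)$ and $\operatorname{Gr}^W_{-2i}H_{2i}(-)$. Both vanish on objects of weights $\geq1$. So the value of each on $M$ is the cokernel of the map it induces on $M_1\to M_0$. The cycle map between the two functors is an isomorphism on the heart, hence also on $M$. Finally $\operatorname{Gr}^W_{-2i}=W_{-2i}$ on $H^{BM}_{2i}(X,\Q)$, whose weights are at least $-2i$.
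\end{proof}

\end{document}
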